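\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\dbar}{\overline\partial}
\newcommand{\rmd}{\mathrm d}
\newcommand{\per}{{\rm per}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
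\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Bound states of periodic Pauli operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A periodic potential is expected to broaden the Aharonov--Casher zero modes of a planar Pauli operator with periodic field into continuous spectrum. We prove that this can fail as soon as the flux $\Phi$ through a period cell exceeds two quanta: there are smooth, arbitrarily weak potentials for which the bottom of the spectrum is an isolated eigenvalue with one state per cell. Conversely, if $\Phi$ is rational, every eigenvalue of a smooth periodic magnetic Schr\"odinger operator carries either $\Phi$ states per cell or an integer number less than $\Phi/2$. All these values occur, and the threshold two is sharp.
\end{abstract}

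\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Our subject is the point spectrum of $P-V$, where
$$
P:=\big(\sigma\cdot(-i\nabla-A)\big)^2=\begin{pmatrix}P^+&0\\0&P^-\end{pmatrix},
\qquad P^\pm=(-i\nabla-A)^2\mp B\,,
$$
is the Pauli operator in $L_2(\R^2,\C^2)$, and where the magnetic field $B=\curl A$ and the potential $V$ are periodic with respect to a lattice $\Lambda$. Let $\cC$ be a period cell and suppose that the flux
$$
\Phi:=\frac1{2\pi}\int_{\cC}B\,\rmd x
$$
is positive. Then $P^-$ is positive definite, and $0$ is an isolated eigenvalue of $P^+$ with $\Phi$ states per cell. This is the periodic form of the Aharonov--Casher theorem \cite{DN}. For a constant field the eigenspace is the lowest Landau level.

For compactly supported $B$ and $V$ the effect of a weak attractive potential on the zero modes is well understood. They turn into discrete eigenvalues, whose number is determined by the flux \cite{W}. The asymptotics of these eigenvalues were found by Frank, Morozov and Vugalter \cite{FMV} in the radial case and by Baur \cite{Ba} without symmetry. In the periodic case one expects bands of continuous spectrum instead, because a state bound by one well tunnels to the others. For $\Phi=0$ there are indeed no eigenvalues at all \cite{T,BS,So}. For $\Phi>0$ some eigenvalues are evidently possible, and the problem is to decide which.

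We show that the answer depends on the flux. If $\Phi>2$, tunneling can be suppressed \emph{exactly}, and between all pairs of wells at once. The ground state energy is then an isolated eigenvalue, and the eigenspace is spanned by the magnetic translates of one function with Gaussian decay. In the opposite direction, we show for rational $\Phi$ and for potentials of any size that the number $m$ of states per cell of an eigenvalue satisfies
\begin{equation}\label{eq:alt}
m=\Phi\qquad\text{or}\qquad m\in\N\,,\quad m<\Phi/2\,.
\end{equation}
Since $P^-$ and $(-i\nabla-A)^2$ differ from $P^+$ by periodic potentials, \eqref{eq:alt} applies to each spin component and to magnetic Schr\"odinger operators.

\bigskip

The number two has the following origin. We write $\zeta=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$ and $\dbar=\frac12(\partial_1+i\partial_2)$, and we let $b$ be the mean value of $B$. There is a periodic function $\xi_1$ such that
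$$
\xi:=\tfrac b4|\zeta|^2+\xi_1
$$
solves $\Delta\xi=B$. In the gauge $A=(-\partial_2\xi,\partial_1\xi)$ one has
$$
P^+=Q^*Q\,,\qquad P^-=QQ^*\,,\qquad Q:=2e^{-\xi}\,\dbar\,e^{\xi}\,.
$$
These operators commute with the magnetic translations
$$
(T_n\psi)(\zeta):=e^{\frac{ib}2\im(\zeta\overline n)}\psi(\zeta-n)\,,\qquad n\in\Lambda\,.
$$
The zero modes are the square-integrable functions $e^{-\xi}f$ with $f$ entire. The simplest one, $\Omega:=e^{-\xi}$, survives a perturbation $V$ to first order if $\int Ve^{-2\xi}\,\overline f\,\rmd x=0$ for all such $f$. This is orthogonality to a Landau level of the \emph{doubled} field, and it amounts to $b/\pi$ conditions per unit area. The conditions located near $x$ involve only those Fourier coefficients of $Ve^{-2\xi_1}$ whose frequency is close to $bx^\perp$. There are $b\Phi/(2\pi)$ such coefficients per unit area, so the unknowns outnumber the conditions precisely if $\Phi>2$. Thus, as in \cite{FMV}, the outcome is decided by the behavior of a zero mode at infinity.

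\bigskip

Let us describe what was known for $\Phi\neq0$. For a constant field with rational flux, Klopp \cite{Kl} proved that a generic periodic potential leads to purely absolutely continuous spectrum. Danilov \cite{D1} proved, for a constant field with $1/\Phi\in\N$ and locally square-integrable $V$, that an eigenvalue must be a Landau level shifted by the mean of the potential. Eigenvalues with $m=\Phi$ other than the Aharonov--Casher level were constructed by Novikov and Veselov \cite{NV} by means of Laplace transformations; see also \cite{D2}. We know of no earlier example with a bounded potential and $m\neq\Phi$. Closest in spirit is the work of Fefferman, Shapiro and Weinstein \cite{FSW}, who found magnetic double wells without tunneling. There one splitting has to vanish, whereas a lattice imposes infinitely many conditions.

Our construction combines the implicit function theorem with the sampling and interpolation theorems for the Bargmann--Fock space. It does not use Floquet theory and works for irrational flux as well. The proof of \eqref{eq:alt} uses large complex quasi-momenta, as does Thomas's argument \cite{T}. For $\Phi\neq0$ the fiber operators are nearly singular in this limit, so that his resolvent estimate is not available. We compare instead the growth rates of several holomorphic vector bundles.

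\subsection{Main results}

All our results are stated under the following hypothesis.

\begin{assumption}\label{ass}
The field $B$ and all potentials are real-valued, smooth and $\Lambda$-periodic, and $\Phi>0$.
\end{assumption}

We denote the mean value of $V$ by $\langle V\rangle$. If $E_\lambda$ is the orthogonal projection onto $\ker(P^+-V-\lambda)$, the \emph{number of states per cell} is
$$
m(\lambda):=\tr\big(\chi_{\cC}E_\lambda\chi_{\cC}\big)\,.
$$
It equals $|\cC|$ times the jump of the integrated density of states at $\lambda$.

\begin{theorem}[Case of flux greater than two]\label{main}
Let $\Phi>2$. Then there are a non-constant potential $V_0$, a constant $c>0$ and potentials
$$
V_\alpha=\alpha V_0+O(\alpha^2)\qquad\text{in every }C^k
$$
such that for all sufficiently small $\alpha>0$
$$
\spec(P-V_\alpha)\subset\{0\}\cup[c\alpha,\infty)
$$
and $0$ is an eigenvalue of $P^+-V_\alpha$ with $m(0)=1$. The eigenspace has a Riesz basis $(T_n\phi_\alpha)_{n\in\Lambda}$, where $\phi_\alpha$ has no zeros and
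$$
\ln|\phi_\alpha(x)|=-\tfrac b4|x|^2+O(|x|^{1/2})\qquad\text{as}\ |x|\to\infty\,.
$$
\end{theorem}

The leading term $V_0$ is explicit; see \eqref{eq:W}. By adding a constant of order $\alpha$ one can make $V_\alpha$ non-negative, and the eigenvalue then becomes negative.

\begin{theorem}[Case of rational flux]\label{mainrat}
Let $\Phi=p/q$ with coprime $p,q\in\N$, and let $\lambda$ be an eigenvalue of $P^+-V$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $m(\lambda)$ is an integer and $m(\lambda)<\Phi/2$.
\item[(ii)] $m(\lambda)=\Phi$ and $\lambda+\langle V\rangle=2bd/p$ for some $d\in\N_0$. Here $d=0$ only if $V$ is constant.
\end{enumerate}
\end{theorem}

Every value in (i) is attained already for a constant field. To see this, apply Theorem \ref{main} to a lattice which contains $\Lambda$ with index $m<\Phi/2$. Together the two theorems give a sharp threshold.

\begin{corollary}\label{threshold}
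For rational $\Phi$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\Phi>2$.
\item[(b)] There are non-constant $V$ with arbitrarily small $\|V\|_\infty$ such that $P-V$ has an eigenvalue $\lambda\leqslant\|V\|_\infty$.
\end{enumerate}
If $B$ is constant, they are also equivalent to
\begin{enumerate}
\item[(c)] There is a non-constant $V$ such that $\inf\spec(P-V)$ is an eigenvalue.
\end{enumerate}
\end{corollary}

For rational flux there is no singular continuous spectrum \cite{GN}. Hence for rational $\Phi\leqslant2$ every sufficiently weak non-constant potential turns all the zero modes into absolutely continuous spectrum.

\begin{remark}
Case (ii) occurs even for $(-i\nabla-A)^2$ with a non-constant field depending on $x_1$ only. Let $f(x_1)$ be a non-constant solution of $f''=6-3e^f$. It is periodic, and $B:=3-e^f$ has mean value one. Moreover, $B>0$ if $f$ is close to $\ln2$. The function $\psi:=e^{-\xi}\partial(2\xi-f)\in L_2(\R^2)$ satisfies $Q\psi=\frac12e^{f-\xi}$ and $Q^*Q\psi=e^f\psi$, that is,
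$$
(-i\nabla-A)^2\psi=3\psi\,.
$$
This disproves the conjecture, which goes back to \cite[Sec.~6.5]{CFKS}, that every non-constant field depending on one variable gives purely absolutely continuous spectrum. The ansatz is a Laplace transformation as in \cite{NV}, but we have not seen this consequence recorded.
\end{remark}

We leave two questions open. We do not know whether Theorem \ref{mainrat} has an analogue for irrational flux, and we do not describe all the potentials for which (i) or (ii) occurs.

\subsection{Persistence of a zero mode}

Theorem \ref{main} rests on the following more general statement. It says that for $\Phi>2$ the first order condition is the only obstruction to the survival of $\Omega$.

\begin{theorem}[Persistence of a zero mode]\label{persist}
Let $\Phi>2$ and let $V_0$ satisfy
\begin{equation}\label{eq:first}
V_0\,\Omega\perp\ker P^+\,.
\end{equation}
Then for all sufficiently small $|\alpha|$ there are potentials $V_\alpha$ with $V_\alpha=\alpha V_0+O(\alpha^2)$ in every $C^k$, and smooth functions $h_\alpha$ with $h_\alpha(0)=0$ and
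\begin{equation}\label{eq:holder}
|h_\alpha(\zeta)-h_\alpha(\eta)|\leqslant C|\alpha|\,|\zeta-\eta|^{1/2}\,,
\end{equation}
such that $\phi_\alpha:=e^{h_\alpha}\Omega$ is a Schwartz function and $(P^+-V_\alpha)\phi_\alpha=0$.
\end{theorem}

The potentials satisfying \eqref{eq:first} form an infinite-dimensional space; see Remark \ref{infinite}.

In Section \ref{sec:exist} we first solve the eigenvalue equation up to a remainder of a special form, and then deduce from self-adjointness that the remainder vanishes. This proves Theorem \ref{persist}, and a suitable choice of $V_0$ gives Theorem \ref{main}. The proof of Theorem \ref{mainrat} in Section \ref{sec:rat} is independent of this. By scaling we assume from now on that
$$
b=1\,,\qquad\text{so that}\qquad|\cC|=2\pi\Phi\,.
$$
Inner products are anti-linear in the first argument. We identify $\R^2$ with $\C$ and write $e_G(x):=e^{iG\cdot x}$.

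\section{Proof of Theorems \ref{main} and \ref{persist}}\label{sec:exist}

Throughout this section $\Phi>2$.

\subsection{Reduction to a quadratic equation}

Let $S$ be the Beurling transform, that is, the Fourier multiplier with $S\dbar=\partial$. It is bounded in $L_4=L_4(\R^2)$. For $g\in L_4$ there is a function $h$ with $h(0)=0$,
\begin{equation}\label{eq:h}
2\dbar h=e^{2\xi_1}g\,,\quad 2\partial h=S(e^{2\xi_1}g)\,,\quad |h(\zeta)-h(\eta)|\leqslant C\|g\|_4|\zeta-\eta|^{1/2}\,;
\end{equation}
see \cite[Ch.~V]{A}. Since $Qe^{h-\xi}=e^{2\xi_1}g\,e^{h-\xi}$ and $Q^*=-2\partial+2(\partial\xi)$, we find for smooth $g$
\begin{equation}\label{eq:ric}
P^+e^{h-\xi}=e^{2\xi_1}\big(Lg-N(g)\big)e^{h-\xi}\,,
\end{equation}
where
$$
L:=\overline\zeta-2\partial\,,\qquad N(g):=g\,S(e^{2\xi_1}g)\,.
$$
The quadratic map $N$ is bounded from $L_4$ to $L_2$. Our task is to find $g$ such that $Lg-N(g)$ is real and periodic.

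\subsection{The linear problem}

The kernel of $L^*$ is the Bargmann--Fock space
$$
\cF:=\big\{e^{-|\zeta|^2/2}f\in L_2:\ f\ \text{entire}\big\}\,.
$$
It contains the coherent states
$$
c_\eta(\zeta):=\pi^{-1/2}e^{-|\zeta-\eta|^2/2+i\im(\zeta\overline\eta)}\,,\qquad\eta\in\C\,,
$$
and $\langle c_\eta,F\rangle=\sqrt\pi\,F(\eta)$ for $F\in\cF$. We shall use the following theorem of Lyubarskii \cite{Ly} and of Seip and Wallst\'en \cite{SW}. \emph{Let $\mathcal L\subset\C$ be a lattice. If its cell has area less than $\pi$, then $\sum_{\eta\in\mathcal L}|\langle c_\eta,F\rangle|^2\asymp\|F\|^2$ for $F\in\cF$. If its cell has area greater than $\pi$, then $\|\sum_{\eta\in\mathcal L}t_\eta c_\eta\|^2\asymp\sum|t_\eta|^2$ for $t\in\ell_2(\mathcal L)$.}

Let $\Pi$ and $M$ be the integral operators with kernels
$$
\Pi(\zeta,\eta):=\pi^{-1/2}c_\eta(\zeta)\,,\qquad M(\zeta,\eta):=-\frac{\Pi(\zeta,\eta)}{2(\overline\zeta-\overline\eta)}\,.
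$$
In $L_2$ the first one is the orthogonal projection onto $\cF$. Both act on all functions which are uniformly locally in $L_2$, and in particular on $L_2^\per:=L_2(\C/\Lambda)$. From $L=-2e^{|\zeta|^2/2}\partial\,e^{-|\zeta|^2/2}$ and $\partial(1/\overline\zeta)=\pi\delta$ one obtains for such functions
\begin{equation}\label{eq:LM}
LM=1-\Pi\,.
\end{equation}

Let $\tau_y\psi:=\psi(\cdot-y)$. We call a bounded real-linear operator $X$ between two of the spaces $L_2$, $L_4$, $L_2^\per$ \emph{smooth} if $y\mapsto\tau_yX\tau_{-y}$ is $C^\infty$ in operator norm. Sums, products, adjoints and inverses of smooth operators are smooth. So are $S$, complex conjugation and multiplication by a smooth periodic function.

\begin{lemma}\label{bounded}
The operators $\Pi:L_2\to L_2$, $\Pi:L_2^\per\to L_2$, $M:L_2\to L_4$, $M:L_2^\per\to L_4$ and
$$
\Sigma:=\sum_{n\in\Lambda}c_{n/2}\langle c_{n/2},\cdot\,\rangle:\ L_2\to L_2
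$$
are bounded and smooth.
\end{lemma}

\begin{proof}
The kernels of $\Pi$ and $M$ have the form $k(\zeta-\eta)e^{i\im(\zeta\overline\eta)}$, where the product of $k$ with any polynomial lies in $L_1\cap L_{4/3}$. Conjugation by $\tau_y$ multiplies $k(\zeta)$ by $e^{-i\im(\zeta\overline y)}$. Hence the assertions about $\Pi$ and $M$ on $L_2$ follow from Young's inequality. The kernel of $\tau_y\Sigma\tau_{-y}$ is
$$
\frac1\pi\sum_n e^{-|\zeta-y-n/2|^2/2-|\eta-y-n/2|^2/2}\,e^{\frac i2\im((\zeta-\eta)\overline n)}\,.
$$
This kernel and each of its $y$-derivatives are $O(e^{-|\zeta-\eta|^2/8})$, which settles the case of $\Sigma$.

The operators $\Pi$ and $M$ commute with $e^{i\im(\zeta\overline a)}\tau_a$, and for $a=-iG$ the latter maps $1$ to $e_G$. Therefore they map a periodic function $U=\sum_G\widehat U_Ge_G$, where $G$ runs through the dual lattice, to
\begin{equation}\label{eq:op}
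\sum_G\widehat U_G\,e_G(\zeta)\,\mu(\zeta+iG)
\end{equation}
with $\mu=\Pi1=2e^{-|\zeta|^2/2}$ and $\mu=M1=(1-e^{-|\zeta|^2/2})/\overline\zeta$, respectively. (The last formula follows from \eqref{eq:LM}, since $L$ is injective on bounded functions.) Conjugation by $\tau_y$ replaces $\mu$ by $\tau_y\mu$, so it suffices to estimate \eqref{eq:op} for these two functions and their derivatives.

If $\mu$ is a Schwartz function, the $L_2$-norm of \eqref{eq:op} is at most $C\|\widehat U\|_{\ell_2}$ by the Cauchy--Schwarz inequality. Now assume only that $|\mu|+|\nabla\mu|\leqslant(1+|\zeta|)^{-1}$, and put $\Theta(y,\zeta):=\sum_G\widehat U_Ge_G(\zeta)\mu(y+iG)$. We use the Sobolev embedding $W^{1,4}\subset L_\infty$ in $y$, then the Hausdorff--Young inequality in $\zeta$, and then the Hardy--Littlewood--Sobolev inequality. This gives
\begin{align*}
\int|\Theta(\zeta,\zeta)|^4\,\rmd\zeta
&\leqslant C\iint_{|y-\zeta|<1}\big(|\Theta|^4+|\nabla_y\Theta|^4\big)\,\rmd\zeta\,\rmd y\\
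&\leqslant C\int\Big(\sum_G\frac{|\widehat U_G|^{4/3}}{(1+|y+iG|)^{4/3}}\Big)^3\rmd y
\leqslant C\|\widehat U\|_{\ell_2}^4\,.
\end{align*}
Here and below $\rmd\zeta$ denotes area measure.
\end{proof}

Let $J:L_2\to L_2^\per$ be the adjoint of $\Pi:L_2^\per\to L_2$. If $F\in\cF$ is a Schwartz function, then $JF=\sum_{n\in\Lambda}\tau_nF$. The operator
$$
K:=J^*J+\Sigma+1-\Pi\qquad\text{in}\ L_2
$$
is smooth and is reduced by $\cF$.

\begin{lemma}\label{linear}
The operator $K$ is invertible. Moreover, for $F\in\cF$,
\begin{equation}\label{eq:anti}
\Pi\,\overline{JF}=\sum_{n\in\Lambda}\overline{\langle c_{-n/2},F\rangle}\,c_{n/2}\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:op} we have $\Pi e_G=2\sqrt\pi\,c_{-iG}$, so that
$$
\|JF\|^2=\frac{4\pi}{|\cC|}\sum_G|\langle c_{-iG},F\rangle|^2\,.
$$
The cell of the dual lattice has area $2\pi/\Phi<\pi$. Hence $J^*J$ is positive definite on $\cF$, and $K$ is invertible.

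Let $F=e^{-|\zeta|^2/2}f$ and $F_1=e^{-|\zeta|^2/2}f_1$ with polynomials $f$ and $f_1$. By the mean value property,
\begin{align*}
\int F_1\,\tau_nF\,\rmd\zeta&=e^{-|n|^2/4}\int e^{-|\zeta-n/2|^2}f_1(\zeta)f(\zeta-n)\,\rmd\zeta\\
&=\pi F_1(n/2)F(-n/2)\,.
\end{align*}
Taking complex conjugates and summing over $n$, we see that both sides of \eqref{eq:anti} have the same inner product with $F_1$. The general case follows by density.
\end{proof}

\subsection{Proof of Theorem \ref{persist}}

Put $U_0:=e^{-2\xi_1}V_0$. Condition \eqref{eq:first}, applied to the zero modes $e^{\zeta\overline\eta-\xi}$, says that $\Pi U_0=0$.

\emph{First step. Solution up to a remainder.}
For $g\in L_4$ let
$$
F:=K^{-1}\Pi N(g)\in\cF\,,\qquad U:=\alpha U_0-2\re JF\in L_2^\per\,,
$$
and consider the equation
\begin{equation}\label{eq:fix}
g=M\big(U+N(g)\big)\,.
\end{equation}
By Lemmas \ref{bounded} and \ref{linear}, the right side is the sum of $\alpha MU_0$ and a bounded quadratic map of the real Banach space $L_4$. Hence for small $|\alpha|$ there is a unique small solution $g=g_\alpha$, and $\|g_\alpha\|_4\leqslant C|\alpha|$. The corresponding function $U=U_\alpha$ is real, and $U_\alpha-\alpha U_0=O(\alpha^2)$ in $L_2^\per$.

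To prove regularity we use the parameter trick of \cite{An}. The function $\tau_yg_\alpha$ is the unique small solution of the equation obtained from \eqref{eq:fix} by replacing $U_0$ with $\tau_yU_0$ and conjugating all operators by $\tau_y$. That equation depends smoothly on $(\alpha,y)$. By the implicit function theorem, $\tau_yg_\alpha\in L_4$ is a $C^\infty$ function of $(\alpha,y)$ near $(0,0)$, and therefore so is $\tau_yU_\alpha\in L_2^\per$. Thus $g_\alpha$ and $U_\alpha$ belong to all Sobolev spaces over $L_4$ and $L_2^\per$, respectively, and depend smoothly on $\alpha$ in these spaces. In particular,
$$
V_\alpha:=e^{2\xi_1}U_\alpha=\alpha V_0+O(\alpha^2)\qquad\text{in every}\ C^k\,.
$$
Define $h=h_\alpha$ by \eqref{eq:h}. It satisfies \eqref{eq:holder} and its derivatives are bounded, so $\phi:=e^{h-\xi}$ is a Schwartz function.

By \eqref{eq:LM} and \eqref{eq:fix} we have $Lg-N(g)=U+R$, where
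$$
R:=-\Pi\big(U+N(g)\big)=J^*JF+\Pi\,\overline{JF}-KF=\Pi\,\overline{JF}-\Sigma F\,.
$$
In view of \eqref{eq:ric} and \eqref{eq:anti} this means that $H:=P^+-V_\alpha$ satisfies
\begin{equation}\label{eq:rem}
H\phi=e^{2\xi_1}R\,\phi\,,\qquad R=\sum_{n\in\Lambda}t_nc_{n/2}\,,\qquad t_{-n}=-\overline{t_n}\,,
\end{equation}
with the square-summable coefficients $t_n=\overline{\langle c_{-n/2},F\rangle}-\langle c_{n/2},F\rangle$.

\emph{Second step. The remainder vanishes.}
From \eqref{eq:rem} and the definition of $T_n$ we get
$$
\langle T_n\phi,H\phi\rangle=\sqrt\pi\,e^{-|n|^2/8}\int\overline{c_{n/2}(\zeta)}\,e^{h(\zeta)+\overline{h(\zeta-n)}}R(\zeta)\,\rmd\zeta\,.
$$
Let $s_n$ be this number divided by $\sqrt\pi\exp\big(-|n|^2/8+h(n/2)+\overline{h(-n/2)}\big)$. Since $H$ is symmetric and commutes with $T_n=T_{-n}^*$, we have $s_{-n}=\overline{s_n}$. On the other hand, \eqref{eq:holder} implies
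$$
\big|s_n-\langle c_{n/2},R\rangle\big|\leqslant C|\alpha|\int e^{-|\zeta-n/2|^2/4}|R(\zeta)|\,\rmd\zeta\,,
$$
and the $\ell_2$-norm of the right side is at most $C|\alpha|\,\|R\|$. The opposite symmetries of $t$ and $s$ give $\re\sum_n\overline{t_n}s_n=0$, and therefore
$$
\|R\|^2=\re\sum_n\overline{t_n}\big(\langle c_{n/2},R\rangle-s_n\big)\leqslant C|\alpha|\,\|t\|_{\ell_2}\|R\|\,.
$$
The cell of $\Lambda/2$ has area $\pi\Phi/2>\pi$, so $\|t\|_{\ell_2}\leqslant C\|R\|$. Hence $R=0$ for small $|\alpha|$, that is, $H\phi=0$. \qed

\subsection{The choice of the potential}

For $s>0$ let $\cF_s$ be the space of entire functions with $\int|f|^2e^{-s|\zeta|^2/2}\,\rmd\zeta<\infty$. Its reproducing kernel is $k^s_\eta(\zeta)=\frac s{2\pi}e^{s\zeta\overline\eta/2}$.

Multiplying the Weierstrass sigma function of $\Lambda$ by a suitable factor $e^{a\zeta^2}$, one obtains an entire function $\theta$, with simple zeros exactly on $\Lambda$, such that
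$$
\vartheta:=|\theta|^2e^{-|\zeta|^2/(2\Phi)}
$$
is periodic. The polarization $\theta(\zeta)\overline{\theta(\eta)}e^{-\zeta\overline\eta/(2\Phi)}$ is bounded by $Ce^{|\zeta-\eta|^2/(4\Phi)}$. In other words, $\vartheta$ extends to an entire function on $\C^2$ with $|\vartheta(x+iy)|\leqslant Ce^{|y|^2/\Phi}$ for $x,y\in\R^2$. Shifting the contour of integration gives $|\widehat\vartheta_G|\leqslant Ce^{-\Phi|G|^2/4}$. Since $\Phi>2$, the functions
\begin{equation}\label{eq:W}
W:=\sum_Ge^{|G|^2/2}\,\widehat\vartheta_G\,e_G\,,\qquad V_0:=-e^{2\xi_1}W
\end{equation}
are smooth, real and periodic. Let $\cK_0$ be the closed span of the functions $T_n\Omega$, $n\in\Lambda$.

\begin{lemma}\label{toeplitz}
The potential $V_0$ satisfies \eqref{eq:first}, and there is a $c>0$ such that
$$
-\langle\psi,V_0\psi\rangle\geqslant c\,\dist(\psi,\cK_0)^2\qquad\text{for all}\ \psi\in\ker P^+\,.
$$
\end{lemma}

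\begin{proof}
Let $s:=1-1/\Phi$ and let $\Theta:\cF_s\to\cF_1$ be multiplication by $\theta$. For entire $f$,
$$
\int|\theta f|^2e^{-|\zeta|^2/2}\,\rmd\zeta=\int\vartheta|f|^2e^{-s|\zeta|^2/2}\,\rmd\zeta\asymp\int|f|^2e^{-s|\zeta|^2/2}\,\rmd\zeta\,.
$$
Indeed, $\vartheta$ is bounded away from zero outside small discs around the points $n\in\Lambda$. The integral over such a disc is controlled by that over a surrounding annulus, by Cauchy's formula for $f(\zeta+n)e^{-s\zeta\overline n/2}$. Hence $\Theta$ is bounded, and its range is the closed subspace of all functions vanishing on $\Lambda$. Thus $\ker\Theta^*$ is the closed span of the $k^1_n$, and $\|\Theta^*f\|\geqslant c\dist(f,\ker\Theta^*)$.

We claim that for $f_1,f\in\cF_1$
\begin{equation}\label{eq:toep}
\int W\,\overline{f_1}\,f\,e^{-|\zeta|^2/2}\,\rmd\zeta=s^{-1}\langle\Theta^*f_1,\Theta^*f\rangle\,.
\end{equation}
For $f_1=f=k^1_\eta/\|k^1_\eta\|$ the left side is the convolution of $W$ with $(2\pi)^{-1}e^{-|\zeta|^2/2}$ at $\eta$, which equals $\vartheta(\eta)$. The right side has the same value, since $\Theta^*k^1_\eta=\overline{\theta(\eta)}k^s_\eta$. Analytic continuation gives \eqref{eq:toep} for all pairs of reproducing kernels, and the claim follows by density.

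The map $f\mapsto e^{-\xi}f$ is an isomorphism of $\cF_1$ onto $\ker P^+$ which takes $k_n^1$ to a multiple of $T_n\Omega$. The left side of \eqref{eq:toep} equals $-\langle e^{-\xi}f_1,V_0e^{-\xi}f\rangle$. Both assertions follow.
\end{proof}

\begin{remark}\label{infinite}
In \eqref{eq:W} one may replace $\vartheta$ by its product with any real trigonometric polynomial. The polarization of this product still vanishes at $\eta=0$, and so the resulting potential still satisfies \eqref{eq:first}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{persist} with $V_0$ from \eqref{eq:W}. This potential is non-zero and satisfies \eqref{eq:first}, so it is not constant.

Define $I_\alpha:\ell_2(\Lambda)\to L_2$ by $I_\alpha t:=\sum_nt_nT_n\phi_\alpha$. Since $|\cC|>2\pi$, the theorem quoted above shows, after a dilation by $\sqrt2$, that $I_0$ is bounded from below. By \eqref{eq:holder} we have $|\phi_\alpha-\Omega|\leqslant C\alpha e^{-|\zeta|^2/8}$, so $\|I_\alpha-I_0\|\leqslant C\alpha$. Hence for small $\alpha$ the $T_n\phi_\alpha$ are a Riesz basis of $\cK_\alpha:=\ran I_\alpha\subset\ker(P^+-V_\alpha)$. Moreover, $I_0^*I_\alpha$ is invertible, so that
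\begin{equation}\label{eq:split}
L_2=\cK_\alpha+\cK_0^\perp\,.
\end{equation}

We have $Q=e^{-\xi_1}De^{\xi_1}$, where $D:=2\dbar+\zeta/2$ satisfies $[D,D^*]=2$. Therefore $P^-\geqslant\gamma$ for some $\gamma>0$, and $P^+\geqslant\gamma$ on $(\ker P^+)^\perp$. Let $\psi\perp\cK_0$ be in the form domain, and write $\psi=\psi_0+\psi_1$ with $\psi_0\in\ker P^+$ and $\psi_1\perp\ker P^+$. Then $\psi_0\perp\cK_0$, and Lemma \ref{toeplitz} gives, for small $\alpha>0$,
\begin{align*}
\|Q\psi\|^2-\langle\psi,V_\alpha\psi\rangle
&\geqslant\gamma\|\psi_1\|^2+c\alpha\|\psi_0\|^2-C\alpha\|\psi_1\|\|\psi\|-C\alpha^2\|\psi\|^2\\
&\geqslant\tfrac12c\alpha\|\psi\|^2\,.
\end{align*}
Adding an element of $\cK_\alpha$ to $\psi$ does not change the left side. By \eqref{eq:split}, the form is therefore at least $\frac12c\alpha\dist(\psi,\cK_\alpha)^2$ for \emph{all} $\psi$ in its domain. Hence $\ker(P^+-V_\alpha)=\cK_\alpha$, and the rest of the spectrum lies in $[c\alpha/2,\infty)$. The spectrum of $P^--V_\alpha$ lies above $\gamma-C\alpha$.

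Finally, $I_\alpha I_\alpha^*$ commutes with the $T_n$. Hence the translates of $\widetilde\phi:=(I_\alpha I_\alpha^*|_{\cK_\alpha})^{-1/2}\phi_\alpha$ are an orthonormal basis of $\cK_\alpha$, and $m(0)=\sum_n\int_\cC|T_n\widetilde\phi|^2\,\rmd x=1$.
\end{proof}

\section{Proof of Theorem \ref{mainrat} and Corollary \ref{threshold}}\label{sec:rat}

\subsection{Floquet decomposition}

Replacing $V$ by $V+\lambda$ we may assume that $\lambda=0$. With $D=2\dbar+\zeta/2$, $\omega:=e^{-2\xi_1}$ and $U:=\omega V$ we have
$$
P^+-V=e^{\xi_1}\big(D^*\omega D-U\big)e^{\xi_1}\,,\qquad[D,D^*]=2\,.
$$
Let $n_1,n_2$ be a basis of $\Lambda$. Then $T_{n_2}T_{n_1}=\varepsilon\,T_{n_1}T_{n_2}$ with $\varepsilon=e^{\pm2\pi i\Phi}$, so $T_{n_1}^q=T_{qn_1}$ commutes with $T_{n_2}$. Let $\Gamma:=\Z qn_1+\Z n_2$, and let $\cH$ be the Hilbert space of locally square-integrable functions fixed by $T_{qn_1}$ and $T_{n_2}$. These are the sections of a line bundle of degree $p$ over the torus $\C/\Gamma$. We denote by $\cH^s$ the corresponding Sobolev spaces, with norms $\|\cdot\|_s$. For every $z\in\C$ the operator $D+z:\cH^1\to\cH$ is onto, and its kernel, a space of theta functions, has dimension $p$.

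For a complex quasi-momentum $k\in\C^2$ put $z:=i(k_1+ik_2)$ and $w:=-i(k_1-ik_2)$. Conjugating $D^*\omega D-U$ by $e^{ik\cdot x}$ we obtain
$$
H(z,w):=(D^*+w)\,\omega\,(D+z)-U:\ \cH^2\to\cH\,.
$$
This is a holomorphic family of Fredholm operators of index zero, and $H(z,w)^*=H(\overline w,\overline z)$. Real $k$ correspond to $w=\overline z$. Let $\Gamma'$ be the lattice of all $\gamma=iG$ with $G$ in the dual lattice of $\Gamma$. Its cell $\cC'$ has area $2\pi/p$, and
\begin{equation}\label{eq:per}
H(z+\gamma,w+\overline\gamma)=e_{-G}\,H(z,w)\,e_G\,.
\end{equation}
The dimension of $\ker H(z,w)$ takes its minimal value $r$ outside a proper analytic subset of $\C^2$. Such a set meets $\{w=\overline z\}$ in a null set. Since the cell of $\Gamma$ consists of $q$ cells of $\Lambda$, the Floquet decomposition gives
$$
m(0)=r/q\,,\qquad r\geqslant1\,.
$$

\begin{lemma}\label{frame}
There are an entire function $\psi:\C^2\to\bigwedge^r\cH$ with only isolated zeros and an integer $\nu$ with the following properties.
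\begin{enumerate}
\item[(a)] If $\psi(z,w)\neq0$, it is the wedge product of a basis of an $r$-dimensional subspace $\cK(z,w)\subset\ker H(z,w)$.
\item[(b)] The function $\ln\|\psi(z,w)\|^2-\nu p|z|^2/2$ is invariant under $(z,w)\mapsto(z+\gamma,w+\overline\gamma)$ for $\gamma\in\Gamma'$.
\item[(c)] If $\nu=0$, then $\psi(z+\gamma,w+\overline\gamma)=e_{-G}\,\psi(z,w)$.
\end{enumerate}
\end{lemma}

Here and below an operator acts on a wedge product by acting on each factor. The integer $\nu$ plays the role of the Chern number of the eigenvalue.

\begin{proof}
Near any point, a Schur complement identifies $\ker H(z,w)$ holomorphically with the kernel of a finite holomorphic matrix. Cramer's rule gives a holomorphic vector which generically spans $\bigwedge^r\ker H(z,w)$. After division by the greatest common divisor of its components, it has only isolated zeros. It satisfies (a) by continuity. Two such local generators differ by a factor which is holomorphic and non-zero outside a discrete set, and hence everywhere by Hartogs' theorem.

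In view of \eqref{eq:per} these factors define a holomorphic line bundle on the quotient $\mathcal X$ of $\C^2$ by $\Gamma'$. Since $\mathcal X\cong(\C\setminus\{0\})^2$ is a Stein manifold, the bundle is determined by its Chern class \cite[Sec.~7.4]{H}. The map $(z,w)\mapsto z$ is a homotopy equivalence from $\mathcal X$ to $\C/\Gamma'$, so our bundle is isomorphic to the pull-back of a line bundle on $\C/\Gamma'$. The latter can be taken to be trivial if its degree is zero. We can therefore multiply the local generators by non-vanishing functions so that they fit together to an entire function $\psi$ which transforms, apart from $e_{-G}$, with the multipliers of a theta function of $z$ of some degree $\nu$. In the standard normalization the squared moduli of these multipliers are compensated by the weight $e^{-\nu\pi|z|^2/|\cC'|}=e^{-\nu p|z|^2/2}$.
\end{proof}

For a function $f(z,w)$ and $\rho>0$ we introduce the average
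$$
\cA_\rho[f]:=\frac1{2\pi|\cC'|}\int_{\overline w\in\cC'}\int_0^{2\pi}f(\overline w+\rho e^{it},w)\,\rmd t\,\rmd w\,.
$$
Let $\mathcal N(\rho)$ be the average of the function in Lemma \ref{frame}(b). Because of its invariance, one gets the same number by averaging over $z\in\cC'$ and $w=\overline z+\rho e^{it}$. The function is locally integrable and subharmonic in $w$, so
\begin{equation}\label{eq:a}
\mathcal N\ \text{is finite and non-decreasing.}
\end{equation}
The two ways of averaging also show that, as $\rho\to\infty$,
\begin{equation}\label{eq:avg}
\begin{split}
\cA_\rho\big[\ln\|\psi(z,w)\|^2\big]&=\mathcal N(\rho)+\tfrac12\nu p\rho^2+O(1)\,,\\
\cA_\rho\big[\ln\|\psi(\overline w,\overline z)\|^2\big]&=\mathcal N(\rho)+O(1)\,.
\end{split}
\end{equation}

\subsection{Large complex quasi-momenta}

In this subsection $\overline w$ ranges over a bounded neighborhood of the closure of $\cC'$, and all estimates are uniform in $w$. We write $\Psi^j$ for the pseudodifferential operators of order $j$ in $\cH$.

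The operator $A_w:=D^*+w$ satisfies $A_w^*A_w\geqslant2$. Let $M_w:=(A_w^*A_w)^{-1}A_w^*\in\Psi^{-1}$, and let $\Pi_w\in\Psi^{-\infty}$ be the orthogonal projection onto the $p$-dimensional space $\ker(D+\overline w)$. Then $M_wA_w=1$ and $A_wM_w=1-\Pi_w$, and consequently
\begin{equation}\label{eq:fact}
H(z,w)=A_w\,\omega\,(X_w+z)-\Pi_wU\,,\qquad X_w:=D-\omega^{-1}M_wU\,.
\end{equation}
Since the two terms have orthogonal ranges,
\begin{equation}\label{eq:ker}
\ker H(z,w)=\ker(X_w+z)\cap\ker\Pi_wU\,.
\end{equation}
We now show that $X_w$ is similar to an operator which almost satisfies the commutation relation of $D$. The argument is the dressing procedure from the theory of integrable systems.

\begin{lemma}\label{dress}
There is a $\cW=\cW_w\in\Psi^0$ with $\|\cW-1\|\leqslant1/2$ such that $Y:=\cW X_w\cW^{-1}$ satisfies $[Y,Y^*]-2\in\Psi^{-3}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth periodic function. Modulo $\Psi^{-\infty}$ we have
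$$
[M_w,\chi]=2M_w(\partial\chi)M_w\,,\qquad[D,M_w]=-2M_w^2\,,\qquad[D^*,M_w]=0\,.
$$
In particular, $X_w=D+a_1M_w+a_2M_w^2$ modulo $\Psi^{-3}$, with smooth periodic functions $a_1$ and $a_2$. Choose constants $\kappa_j$ and smooth periodic functions $\chi_j$ such that
$$
2\dbar\chi_1=a_1-\kappa_1\,,\qquad2\dbar\chi_2=a_2+(a_1-\kappa_1+2)\chi_1-\kappa_2\,.
$$
Put $\cW:=1+(\chi_1M_w+\chi_2M_w^2)(1-E)$, where $E$ is a spectral projection of $D^*D$ of finite rank, so large that $\|\cW-1\|\leqslant1/2$. Comparing the terms of orders $-1$ and $-2$, we find that $\cW X_w=(D+\kappa_1M_w+\kappa_2M_w^2)\cW$ modulo $\Psi^{-3}$. Hence
$$
Y=D+\kappa_1M_w+\kappa_2M_w^2\qquad\text{modulo}\ \Psi^{-3}\,.
$$
The assertion follows because $[D,D^*]=2$, $[M_w,D^*]\in\Psi^{-\infty}$ and $[\Psi^j,\Psi^l]\subset\Psi^{j+l-1}$.
\end{proof}

\begin{lemma}\label{large}
For all sufficiently large $|z|$ the following hold.
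\begin{enumerate}
\item[(a)] The operator $Y+z:\cH^1\to\cH$ is onto. Its kernel $\cE(z)$ has dimension $p$ and depends holomorphically on $z$. In particular, $r\leqslant p$.
\item[(b)] For $u\in\cE(z)$ and $l\in\N$ one has $\|u\|_{-l}\leqslant C_l|z|^{-l}\|u\|$.
\item[(c)] If $u_1(z),\ldots,u_j(z)\in\cE(z)$ are holomorphic and linearly independent, then
$$
\partial_z\partial_{\overline z}\ln\|u_1\wedge\dots\wedge u_j\|^2\geqslant j/2-C|z|^{-3}\,.
$$
For $j=p$ the left side equals $p/2+O(|z|^{-3})$.
\item[(d)] If $v\in\ker H(\overline w,\overline z)$, then $\|v\|\leqslant C\|\Pi_wv\|$ and $\Pi_wv\perp U\ker(X_w+z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z:=Y+z$ and $Y_3:=[Y,Y^*]-2\in\Psi^{-3}$. For $u\in\cH^1$,
$$
\|Z^*u\|^2=\|Zu\|^2+2\|u\|^2+\langle u,Y_3u\rangle\geqslant2\|u\|^2-C\|u\|_{-1}^2\,.
$$
From $\overline zu=Z^*u-Y^*u$ we get $\|u\|_{-1}\leqslant C|z|^{-1}(\|Z^*u\|+\|u\|)$. Hence $ZZ^*\geqslant1$ for large $|z|$, and $Z$ is onto. Its index is $p$, because it is a compact perturbation of $D+z:\cH^1\to\cH$. Together with \eqref{eq:ker} this proves (a). Part (b) follows from $u=(-z)^{-l}Y^lu$.

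For (c) we may assume that the $u_i$ are orthonormal at the point under consideration. The left side is then the sum of the squared distances of the derivatives $u_i'$ from the span of $u_1,\ldots,u_j$. This is at least $\sum_i\dist(u_i',\cE(z))^2$, with equality if $j=p$. Since $Zu_i'=-u_i$,
$$
\dist(u_i',\cE(z))^2=\langle u_i,(ZZ^*)^{-1}u_i\rangle\,.
$$
Now $ZZ^*u_i=2u_i+Y_3u_i$, and $\|Y_3u_i\|\leqslant C|z|^{-3}$ by (b). So the last expression equals $1/2+O(|z|^{-3})$.

If $v$ is as in (d), the adjoint of \eqref{eq:fact} gives $(X_w+z)^*\omega A_w^*v=U\Pi_wv$. This proves the orthogonality. Since $(X_w+z)^*$ is bounded from below, it also gives $\|(1-\Pi_w)v\|\leqslant\|A_w^*v\|\leqslant C\|\Pi_wv\|$.
\end{proof}

To pass from (c) to the averages $\cA_\rho$ we use

\begin{lemma}\label{mean}
Let $f$ be locally integrable on the set where $\overline w$ lies in the closure of $\cC'$ and $|z-\overline w|>\rho_0$. Assume that, for almost every $w$, one has $\partial_z\partial_{\overline z}f\geqslant-C|z-\overline w|^{-3}$ in the sense of distributions. Then $\cA_\rho[f]\geqslant-C'\ln\rho$ for almost all large $\rho$.
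\end{lemma}

\begin{proof}
The function $f+4C|z-\overline w|^{-1}$ is subharmonic in $z$. Hence $\cA_\rho[f]+4C/\rho$ coincides almost everywhere with a finite convex function of $\ln\rho$.
\end{proof}

\subsection{The case $r<p$}

We show that in this case alternative (i) of Theorem \ref{mainrat} holds. We discard the countably many $w$ for which $\psi(\cdot,w)$ or $\psi(\overline w,\cdot)$ has a zero.

\emph{First step. A lower bound on $\mathcal N$.}
By \eqref{eq:ker}, $\cW\cK(z,w)$ is a holomorphic subbundle of $\cE(z)$. By Lemma \ref{large}(c) we may apply Lemma \ref{mean} to $\ln\|\cW\psi\|^2-r|z-\overline w|^2/2$. Since $\|\cW\psi\|\asymp\|\psi\|$, we obtain from \eqref{eq:avg}
\begin{equation}\label{eq:b}
2\mathcal N(\rho)\geqslant(r-\nu p)\rho^2-C\ln\rho\,.
\end{equation}

\emph{Second step. An upper bound on $\mathcal N$.}
Consider the map
$$
R:=\Pi_wU\cW^{-1}:\ \cE(z)\to\ran\Pi_w
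$$
between spaces of dimension $p$, and let $\varrho(z,w)$ be the norm of its exterior power of order $p-r$. Since $\Pi_wU\cW^{-1}\in\Psi^{-\infty}$, Lemma \ref{large}(b) gives
\begin{equation}\label{eq:small}
\varrho(z,w)\leqslant C_l|z|^{-l}\qquad\text{for all}\ l\,.
\end{equation}
By \eqref{eq:ker} the generic rank of $R$ is $p-r$, so $\varrho>0$ almost everywhere. Moreover, $\ln\varrho$ is locally integrable. Indeed, $\varrho^2$ is comparable with the squared Hilbert--Schmidt norm of the same exterior power of $\Pi_wU$ restricted to $\ker(X_w+z)$, and this is a real-analytic function of $(z,w)$.

Put $\widetilde\psi(z):=\Pi_w\psi(\overline w,\overline z)$. By Lemma \ref{large}(d) we have $\|\widetilde\psi(z)\|\asymp\|\psi(\overline w,\overline z)\|$, and the $r$-dimensional subspace of $\ran\Pi_w$ represented by $\widetilde\psi$ is orthogonal to $\ran R$. Its orthogonal complement in $\ran\Pi_w$ is represented by $*\widetilde\psi$, where $*$ is the anti-linear Hodge star of $\ran\Pi_w$. The vector $*\widetilde\psi$ is holomorphic in $z$ and has the same norm as $\widetilde\psi$.

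Locally in $z$ choose a holomorphic basis $u_1,\ldots,u_p$ of $\cE(z)$ such that $u_1\wedge\dots\wedge u_r=\cW\psi$. Then $Ru_1=\dots=Ru_r=0$ and
$$
Ru_{r+1}\wedge\dots\wedge Ru_p=\delta(z)\,{*\widetilde\psi}(z)
$$
with a holomorphic function $\delta$. It follows that
$$
\varrho=|\delta|\,\frac{\|\widetilde\psi\|\,\|\cW\psi\|}{\|u_1\wedge\dots\wedge u_p\|}\,.
$$
Since $\ln|\delta|$ is subharmonic, the case $j=p$ of Lemma \ref{large}(c) shows that Lemma \ref{mean} applies to
$$
f:=\ln\varrho^2-\ln\|\widetilde\psi\|^2-\ln\|\cW\psi\|^2+\tfrac12p|z-\overline w|^2\,.
$$
Together with \eqref{eq:avg} and \eqref{eq:small} this gives, as $\rho\to\infty$ outside a null set,
\begin{equation}\label{eq:c}
\frac{2\mathcal N(\rho)+\frac12(\nu-1)p\rho^2}{\ln\rho}\to-\infty\,.
\end{equation}

From \eqref{eq:a} and \eqref{eq:c} we get $\nu<1$, and from \eqref{eq:b} and \eqref{eq:c} we get $2r<(\nu+1)p$. Since $\nu$ is an integer and $r\geqslant1$, we conclude that
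$$
\nu=0\qquad\text{and}\qquad m(0)=r/q<\Phi/2\,.
$$

\emph{Third step. Divisibility.}
It remains to show that $q$ divides $r$, which is a form of the Diophantine equation of \cite{DAZ}. For $u\in\cH$ the Bloch function $e^{ik\cdot x}u$ is an eigenfunction of $T_{qn_1}$ and $T_{n_2}$ with eigenvalues $\mu_1=e^{-iqk\cdot n_1}$ and $\mu_2=e^{-ik\cdot n_2}$. By Lemma \ref{frame}(c), $\beta:=e^{ik\cdot x}\psi$ is a single-valued holomorphic function of $(\mu_1,\mu_2)\in(\C\setminus\{0\})^2$.

The operator $T_{n_1}$ maps Bloch solutions with multipliers $(\mu_1,\mu_2)$ to Bloch solutions with multipliers $(\mu_1,\varepsilon\mu_2)$. Since $\beta$ has only isolated zeros, there is a holomorphic function $g$ without zeros such that
$$
T_{n_1}\beta(\mu_1,\mu_2)=g(\mu_1,\mu_2)\,\beta(\mu_1,\varepsilon\mu_2)\,.
$$
Iterating this $q$ times, we find $\mu_1^r=\prod_{j=0}^{q-1}g(\mu_1,\varepsilon^j\mu_2)$. The $q$ factors have the same winding number as $\mu_1$ runs through the unit circle. Hence $q$ divides $r$. \qed

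\subsection{The case $r=p$}

Now $m(0)=\Phi$, and we have to compute $\langle V\rangle$. Let $\cE_0(z):=\ker(D+z)=\ran\Pi_{\overline z}$. By Lemma \ref{large}, \eqref{eq:ker} and \eqref{eq:per}, the following holds whenever $|w-\overline z|$ is sufficiently large. The kernel of $H(z,w)$ has dimension exactly $p$, and $\Pi_{\overline z}$ maps it onto $\cE_0(z)$ with a uniformly bounded inverse $\mathcal G(z,w)$.

For fixed $z$ this inverse is holomorphic in $w$ and bounded, so it has a convergent expansion $\mathcal G=\mathcal G_0+\mathcal G_1w^{-1}+\dots$. Inserting this into the equation $H(z,w)\mathcal Gu=0$ and using $\Pi_{\overline z}\mathcal Gu=u$, we obtain
\begin{equation}\label{eq:G1}
\mathcal G_0u=u\,,\qquad(D+z)\mathcal G_1u=Vu\,,\qquad\mathcal G_1u\perp\cE_0(z)
\end{equation}
for all $u\in\cE_0(z)$.

Let $u_1,\ldots,u_p$ be a local holomorphic basis of $\cE_0(z)$, and put
$$
e:=u_1\wedge\dots\wedge u_p\,,\qquad F(z,w):=\langle e(z),\psi(z,w)\rangle\,.
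$$
For large $|w-\overline z|$ the kernels of $H(z,w)$ form a holomorphic bundle. There $\psi$ is locally a scalar multiple of a non-vanishing holomorphic vector, so it cannot have isolated zeros, and $\psi=\|e\|^{-2}F\,\mathcal Ge\neq0$. Hence the entire function $F(z,\cdot)$ has a finite number $d$ of zeros, and by the argument principle $d$ does not depend on $z$. The sum of these zeros is
$$
s(z)=\frac1{2\pi i}\oint w\,\frac{\partial_wF}F\,\rmd w\,,
$$
where the contour is a large circle. This is a smooth function, and by \eqref{eq:per} the function $s(z)-d\,\overline z$ is $\Gamma'$-periodic.

We compute $\partial_{\overline z}s$ at a point where we may assume the $u_i$ to be orthonormal. We have $\partial_{\overline z}F/F=\langle e',\mathcal Ge\rangle$, so an integration by parts gives
$$
\partial_{\overline z}s=-\frac1{2\pi i}\oint\langle e',\mathcal Ge\rangle\,\rmd w=-\sum_i\langle u_i',\mathcal G_1u_i\rangle\,.
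$$
Since $(D+z)u_i'=-u_i$, the component of $u_i'$ orthogonal to $\cE_0(z)$ is $-\frac12(D+z)^*u_i$. Thus \eqref{eq:G1} yields $\partial_{\overline z}s=\frac12\tr(\Pi_{\overline z}V)$. The $\Pi_{\overline z}$ are the Floquet fibers of the projection onto the lowest Landau level, whose kernel equals $1/(2\pi)$ on the diagonal. Averaging over $z\in\cC'$, we therefore obtain
$$
d=\frac1{4\pi}\int_{\C/\Gamma}V\,\rmd x=\frac p2\,\langle V\rangle\,.
$$

Suppose finally that $d=0$. Then $F$ has no zeros, so $\Pi_{\overline z}$ maps $\cK(z,w)$ onto $\cE_0(z)$ for all $w$. Hence $\mathcal G(z,\cdot)$ extends to a bounded entire function, and $\mathcal G_1=0$. By \eqref{eq:G1} we have $Vu=0$ for all $u\in\cE_0(z)$, and so $V=0$. Recalling that we have absorbed $\lambda$ into $V$ and set $b=1$, we obtain alternative (ii). This completes the proof of Theorem \ref{mainrat}. \qed

\subsection{Proof of Corollary \ref{threshold}}

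By Theorem \ref{main}, (a) implies (b) and (c). Conversely, let $\Phi=p/q\leqslant2$ and let $V$ be non-constant. Then alternative (i) of Theorem \ref{mainrat} is impossible, and every eigenvalue $\lambda$ of $P^+-V$ satisfies
\begin{equation}\label{eq:last}
\lambda+\langle V\rangle\geqslant2/p\,.
\end{equation}
If $\|V\|_\infty<1/p$, this excludes $\lambda\leqslant\|V\|_\infty$. Since $P^-$ is positive definite, (b) fails.

Now let $B$ be constant. Then $P^-=P^++2$, so the bottom of the spectrum of $P-V$ belongs to $P^+-V$ alone. All magnetic translates $T_y\Omega$, $y\in\C$, are zero modes. Averaging their Rayleigh quotients over $y\in\cC$ gives $\inf\spec(P^+-V)\leqslant-\langle V\rangle$. By \eqref{eq:last} this number is not an eigenvalue, so (c) fails. \qed

\begin{thebibliography}{CFKS}

\bibitem[A]{A} L.~V. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

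\bibitem[An]{An} S.~B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem[Ba]{Ba} M. Baur, \emph{Weak coupling asymptotics for the Pauli operator in two dimensions}, arXiv:2409.17787.

\bibitem[BS]{BS} M.~Sh. Birman and T.~A. Suslina, \emph{The two-dimensional periodic magnetic Hamiltonian is absolutely continuous}, St. Petersburg Math. J. \textbf{9} (1998), 21--32.

\bibitem[CFKS]{CFKS} H.~L. Cycon, R.~G. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators with application to quantum mechanics and global geometry}, Springer, 1987.

\bibitem[DAZ]{DAZ} I. Dana, Y. Avron and J. Zak, \emph{Quantised Hall conductance in a perfect crystal}, J. Phys. C \textbf{18} (1985), L679--L683.

\bibitem[D1]{D1} L.~I. Danilov, \emph{On the spectrum of the Landau Hamiltonian perturbed by a periodic electric potential}, Sb. Math. \textbf{214} (2023), 1721--1750.

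\bibitem[D2]{D2} L.~I. Danilov, \emph{On eigenvalues of the Landau Hamiltonian with a periodic electric potential}, preprint.

\bibitem[DN]{DN} B.~A. Dubrovin and S.~P. Novikov, \emph{Ground states of a two-dimensional electron in a periodic magnetic field}, Soviet Phys. JETP \textbf{52} (1980), 511--516.

\bibitem[FSW]{FSW} C.~L. Fefferman, J. Shapiro and M.~I. Weinstein, \emph{Quantum tunneling and its absence in deep wells and strong magnetic fields}, Proc. Natl. Acad. Sci. USA \textbf{122} (2025).

\bibitem[FMV]{FMV} R.~L. Frank, S. Morozov and S. Vugalter, \emph{Weakly coupled bound states of Pauli operators}, Calc. Var. Partial Differential Equations \textbf{40} (2011), 253--271.

\bibitem[GN]{GN} C. G\'erard and F. Nier, \emph{The Mourre theory for analytically fibered operators}, J. Funct. Anal. \textbf{152} (1998), 202--219.

\bibitem[H]{H} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

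\bibitem[Kl]{Kl} F. Klopp, \emph{Absolute continuity of the spectrum of a Landau Hamiltonian perturbed by a generic periodic potential}, Math. Ann. \textbf{347} (2010), 675--687.

\bibitem[Ly]{Ly} Yu.~I. Lyubarskii, \emph{Frames in the Bargmann space of entire functions}, Adv. Soviet Math. \textbf{11} (1992), 167--180.

\bibitem[NV]{NV} S.~P. Novikov and A.~P. Veselov, \emph{Exactly solvable two-dimensional Schr\"odinger operators and Laplace transformations}, Amer. Math. Soc. Transl. Ser. 2 \textbf{179} (1997), 109--132.

\bibitem[SW]{SW} K. Seip and R. Wallst\'en, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space II}, J. Reine Angew. Math. \textbf{429} (1992), 107--113.

\bibitem[So]{So} A.~V. Sobolev, \emph{Absolute continuity of the periodic magnetic Schr\"odinger operator}, Invent. Math. \textbf{137} (1999), 85--112.

\bibitem[T]{T} L.~E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

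\bibitem[W]{W} T. Weidl, \emph{Remarks on virtual bound states for semi-bounded operators}, Comm. Partial Differential Equations \textbf{24} (1999), 25--60.

\end{thebibliography}

\end{document}
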